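\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_3}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\title[Hereditary approximation and renormings]
{On the hereditary approximation property and nearly Euclidean renormings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
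A Banach space has the hereditary approximation property if each of its closed
subspaces has the approximation property. It is proved that, for infinitely many $n$,
such a space can be renormed so that all its $n$-dimensional subspaces are within
$\exp(C\sqrt{\log\log n\,\log\log\log n})$ of Euclidean space. This bound is eventually smaller than
every positive power of $\log n$. It follows that the space has martingale type $p$ for all $p<2$ and
martingale cotype $q$ for all $q>2$. That is, it has equivalent uniformly smooth norms, and
equivalent uniformly convex norms, whose power types are as close to $2$ as desired.
This is the martingale form of Szankowski's 1978 theorem on type and cotype.
The same conclusions hold if all subspaces have the compact approximation property, or if all
quotients have the approximation property. If $\ell_2(X)$ has the hereditary approximation
property, the distance estimate holds for the given norm of $X$.
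\end{abstract}

\maketitle

\section*{\S1. Introduction}

A Banach space $X$ is said to have the hereditary approximation property if all of its closed
subspaces have the approximation property. This is the case, for instance, if each of them has a basis.
We show here that such a space must carry equivalent norms which are locally very nearly Euclidean.
Let $d_n(X)$ be the supremum of the distances to Euclidean space of the subspaces of $X$ of dimension at
most $n$, and let $\delta_n(X)$ be the infimum of this number over all equivalent norms.
Theorem~1 asserts that if every subspace of $X$ has the compact approximation property, or if every
quotient of $X$ has the approximation property, then
$$\delta_n(X)\le \exp\bigl(200\sqrt{\log\log n\,\log\log\log n}\,\bigr)
\quad\text{for infinitely many }n .$$
We deduce in Corollary~2 that {\it for every $0<\ep<1$, such a space has an equivalent norm with
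modulus of convexity of power type $2+\ep$, and one with modulus of smoothness of power type $2-\ep$.}
Theorem~3 shows that no renorming is needed in the displayed estimate when the hypothesis on subspaces
is imposed on $\ell_2(X)$.

Our point of departure is H.~Rosenthal's paper \cite{R} on wide-$(s)$ sequences, the
semi-normalized basic sequences which dominate the summing basis. By Theorem~11 of \cite{R}, which goes back to
R.C.~James, a non-reflexive space contains such sequences with constant arbitrarily close to $1$.
Since non-reflexivity does not depend on the norm, this is an obstruction to Euclidean structure
which no renorming can remove. It gives $\delta_n(X)\ge c\sqrt{\log n}$.
Theorem~1 says that {\it any} obstruction of this size which survives all renormings, and indeed a much
smaller one, produces a subspace without the approximation property. It need not come from a
wide-$(s)$ sequence, and it may well occur in a uniformly convex space.

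After the examples of P.~Enflo \cite{E} and A.M.~Davie \cite{D}, A.~Szankowski \cite{S} proved that
the hereditary approximation property implies type $p$ for all $p<2$ and cotype $q$ for all $q>2$.
As far as we know, this is the strongest general necessary condition in the literature.
It gives no information about uniform convexity, because G.~Pisier and Q.~Xu \cite{PX} found a
non-reflexive space which satisfies it. Nor does it control the power type when the space is known to be
uniformly convex (see the second remark after the proof of Proposition~4).
Corollary~2 contains Szankowski's theorem, which we do not use, and shows incidentally that
spaces with the hereditary approximation property are super-reflexive.

In the other direction, W.B.~Johnson \cite{J} constructed non-Hilbertian spaces with the hereditary
approximation property. By Kwapie\'n's theorem, one therefore cannot take $\ep=0$ in Corollary~2.
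The property also holds for weak Hilbert spaces \cite{P3}, and by a theorem of Johnson and Szankowski
\cite{JS} it holds whenever $d_n(X)$ grows slowly enough. Particular spaces close to Hilbert space
which fail the approximation property are given in \cite{Re} and \cite{CGJ}, and R.~Anisca and
C.~Chlebovec \cite{AC} give conditions under which $\ell_2(X)$ contains such a space.
In \cite{Re} the Euclidean distances are of order at most $(\log n)^{1+\ep}$. The exponent $1$ is a natural
barrier for Davie's method. The dimension is doubled at each step, and the reciprocals of the
Euclidean distances available at the successive steps have to be summable.

Two things are thus required for Theorem~1. We must find usable subspaces in a space of which we know only
that it cannot be well renormed, and we must pass from one dimension to a larger one in far fewer steps.

For the first, Proposition~7 uses the minimax theorem to turn the absence of a good norm into a
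random pair of finite sequences. One sequence dominates a large multiple of the other in the Hilbertian sense,
yet the distribution of its terms lies almost below that of the terms of the other.
By adding many independent copies, we obtain in Proposition~9 highly symmetric, quantitatively non-Euclidean
sums of Hilbert spaces inside $X$, with any prescribed multiplicity.

For the second, Proposition~11 compares the normalized traces of an operator on two spaces of enormously different
dimensions. It rests on Lemma~10, a factorization of a sum of squares by matrices over the field with
three elements. That lemma combines the construction used by P.~Hrube\v s \cite{H} for Hurwitz's problem
with the use of two primes in \cite{BBR} and \cite{G}.
Theorem~12 joins the finite-dimensional pieces. Its outline, with traces on overlapping consecutive blocks, is that of
\cite{E} and \cite{D}. For standard facts and terminology we refer to \cite{LT}.

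\section*{\S2}

The scalar field $\K$ may be $\R$ or $\mathbb C$, and subspaces are closed.
We write $B_X$ and $S_X$ for the unit ball and sphere of $X$.
Recall that $X$ has the approximation property (resp.\ the compact approximation property) if its identity is a limit of
finite rank (resp.\ compact) operators, uniformly on compact sets.

\begin{definition}
$d_n(X)$ is the supremum of the Banach--Mazur distances $d(E,\ell_2^{\dim E})$ over the subspaces $E$ of $X$
with $1\le\dim E\le n$, and $\delta_n(X)$ is the infimum of $d_n$ over all equivalent norms on $X$.
For $n\ge16$ we put
$$\psi(n)=\exp\sqrt{\log\log n\,\log\log\log n}\,.$$
\end{definition}

Note that $\psi(n)=(\log n)^{o(1)}$. If $X_0$ has finite codimension $k$ in an infinite-dimensional space $X$,
then $X$ is isomorphic to $X_0\oplus_2\ell_2^k$, and therefore
\begin{equation}\label{codim}
\delta_n(X)\le\delta_n(X_0).
\end{equation}

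\begin{theorem}\label{main}
Suppose that every subspace of $X$ has the compact approximation property, or that every quotient of $X$ has the
approximation property. Then $\delta_n(X)\le\psi(n)^{200}$ for infinitely many $n$.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ satisfy either hypothesis of Theorem~\ref{main}, and let $1<p<2<q<\infty$.
Then $X$ has an equivalent $p$-uniformly smooth norm and an equivalent $q$-uniformly convex norm.
Equivalently, $X$ has martingale type $p$ and martingale cotype $q$.
\end{corollary}

\begin{theorem}\label{l2}
If every subspace of $\ell_2(X)$ has the compact approximation property, then
$d_n(X)\le\psi(n)^{200}$ for infinitely many $n$.
\end{theorem}

We dispose of the corollary first. It follows from Theorem~\ref{main} and the next result.

\begin{proposition}\label{mart}
Suppose that for every $\ep>0$ we have $\delta_n(X)<(\log n)^\ep$ for infinitely many $n$.
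Then the conclusion of Corollary~\ref{cor} holds.
\end{proposition}

\begin{proof}
We use the following theorem of Pisier (\cite{P1}, Lemma~3.1 and Theorem~3.1).
If $1<r\le2$ and $\|\sum_{k\le N}f_k\|_2\le CN^{1/r}\max_k\|f_k\|_\infty$ for all $N$ and all simple $X$-valued
martingale difference sequences $(f_k)$, then $X$ has an equivalent $p$-uniformly smooth norm for each $1<p<r$.

Let $\alpha_N(X)$ and $\beta_N(X)$ be the least constants with
$$\beta_N^{-1}s\le\Bigl\|\sum_{k=1}^Nf_k\Bigr\|_2\le\alpha_Ns,\qquad
s=\Bigl(\sum_{k=1}^N\|f_k\|_2^2\Bigr)^{1/2},$$
for all such sequences of length $N$. These constants increase with $N$, and grouping the
differences into blocks shows that they are submultiplicative.
Fix $\ep>0$. Choose a large $n$ and an equivalent norm for which $d_n\le D=(\log n)^\ep$.
Put $l=\lceil\sqrt{\log n}\,\rceil$ and $m=\lceil64D^4l\rceil$.
Since $n$ is large, $2m^l\le n$ and $2D\le l^{3\ep}$.
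We claim that $\alpha_l,\beta_l\le2D$ for this norm.

Let $f_1,\dots,f_l$ be martingale differences for finite algebras $\mathcal F_0\subset\dots\subset\mathcal F_l$,
with $\mathcal F_0$ trivial. Label the nodes of the $m$-ary tree of height $l$ by atoms, as follows.
The root is labelled by the whole space. If a node of height $k-1$ has label $A$, its children receive
independent labels, drawn from the atoms of $\mathcal F_k$ according to the conditional probability given $A$.
Now choose a branch uniformly at random. Reading $f_k$ from the label of its node of height $k$ gives a
sequence with the original joint distribution, which we still call $(f_k)$.

Let $b_k$ be the mean of the values of $f_k$ on the $m$ children of the branch's node of height $k-1$.
Conditionally on that node's label, $b_k$ is a mean of $m$ independent centered vectors.
Symmetrization and $d_m\le D$ give $\|b_k\|_2\le2Dm^{-1/2}\|f_k\|_2$. Hence $\sum\|b_k\|_2\le s/(4D)$.
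For each fixed labelling, $(f_k-b_k)$ is a martingale difference sequence in the branch variable, with values in
a space of dimension at most $2m^l\le n$. So $\|\sum(f_k-b_k)\|_2$ is within a factor $D$ of
$(\sum\|f_k-b_k\|_2^2)^{1/2}$, which lies between $3s/4$ and $5s/4$.
It follows that $s/(2D)\le\|\sum f_k\|_2\le2Ds$, as claimed.

By submultiplicativity, $\alpha_N$ and $\beta_N$ are $O(N^{3\ep})$ for the new norm, and thus for the original one.
Pairing an $X^*$-valued martingale with the martingale of an almost norming function shows that
$\alpha_N(X^*)\le2\beta_N(X)$. Since $\ep$ was arbitrary, Pisier's theorem gives equivalent $p$-uniformly smooth
norms on both $X$ and $X^*$, for all $1<p<2$. In particular $X$ is reflexive, and the duality between smoothness
and convexity finishes the proof.
\end{proof}

\begin{remarks}
1. Let $X$ be non-reflexive. By Proposition~9 and Theorem~11 of \cite{R}, there are $b_j\in X$ and $f_i\in X^*$,
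all of norm at most $2$, with $f_i(b_j)=1$ for $i\le j$ and $f_i(b_j)=0$ for $i>j$.
Let $h_I$ be the $\pm1$-valued Haar function of a dyadic interval $I\subset\{1,\dots,2^N\}$, $|I|\ge2$, and put
$u_I=|I|^{-1}\sum_jh_I(j)b_j$. A combination of three $f_i$'s, of norm at most $8$, takes the value $h_I(j)$ at each $b_j$.
These combinations are biorthogonal to the $u_I$, so $\|u_I\|\ge1/8$. On the other hand,
$$\sum_{I\ni j}h_I(j)u_I=b_j-2^{-N}\sum_{i\le2^N}b_i$$
has norm at most $4$. As a function of $j$, the left side is a sum of $N$ martingale differences.
Since this applies to every equivalent norm, $\delta_{2^N}(X)\ge\sqrt N/32$.
Thus the closed span of any wide-$(s)$ sequence has a subspace without the compact approximation property.

2. Corollary~\ref{cor} goes beyond Szankowski's theorem even among uniformly convex spaces.
Take for $X$ above the complex Pisier--Xu space \cite{PX}, which has type $p$ and cotype $q$ for all $p<2<q$.
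By \cite{P2}, $X^*$ also has type $p$ for all $p<2$. Fix $0<\theta<1$. Let $F_N$ be the span of the $u_I$, with the norm
obtained by complex interpolation, with parameter $\theta$, between the norm of $X$ and the Euclidean norm in which
the $u_I$ are orthonormal. By interpolation, $Y=(\sum F_N)_2$ is uniformly convex, and $Y$ and $Y^*$ have type $p$ for all $p<2$.
So $Y$ satisfies Szankowski's condition. But in $F_N$ the martingale above has differences of norm at least $1/8$ and sum of
norm at most $4N^{\theta/2}$. Hence $Y$ fails martingale cotype $q$ for $q<2/\theta$.
The same is true of every space in which $Y$ is finitely representable, and Corollary~\ref{cor} shows that all
these spaces have subspaces without the compact approximation property.
\end{remarks}

We turn to the proofs of Theorems~\ref{main} and~\ref{l2}, and begin by determining what it means for $\delta_n(X)$ to be large.

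\begin{definition}
For finite sequences in $X$, write $(y_j)\prec(x_i)$ if
$\sum|\varphi(y_j)|^2\le\sum|\varphi(x_i)|^2$ for all $\varphi\in X^*$.
A {\it gauge} is a function $\rho$ with $0<\rho(x)<\infty$ for $x\ne0$ and
$\rho(\lambda x)=|\lambda|\rho(x)$ for all $x$ and all scalars $\lambda$. It need not be convex.
\end{definition}

The relation $(y_j)\prec(x_i)$ holds exactly when $y_j=\sum_it_{ji}x_i$ for a matrix $(t_{ji})$ of
Euclidean operator norm at most $1$. Indeed, one extends the contraction $(\varphi(x_i))\mapsto(\varphi(y_j))$ by zero on
the orthogonal complement of its domain.
The first lemma below is a form of the criterion of J.~Lindenstrauss and A.~Pe{\l}czy\'nski \cite{LP}.
The second is a quantitative instance of N.J.~Kalton's principle \cite{K} that type greater than $1$ implies local convexity.

\begin{lemma}\label{LP}
Let $\rho$ be a gauge on a space $E$ of dimension at most $n$, and let $m=n^2+1$. Suppose that
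$\sum\rho(y_j)^2\le L^2\sum\rho(x_i)^2$ whenever $(y_j)_{j\le m}\prec(x_i)_{i\le m}$ in $E$.
Then $E$ has a Euclidean norm $|\cdot|_E$ with $\rho\le|\cdot|_E\le L\rho$.
\end{lemma}

\begin{proof}
The Hermitian forms on $E^*$ make up a real vector space $V$ of dimension at most $n^2$.
Define $\hat x\in V$ by $\hat x(\varphi)=|\varphi(x)|^2$. Carath\'eodory's theorem for the cone generated by the points
$(\hat x,\rho(x)^2)$ of $V\times\R$ shows that the hypothesis holds for sequences of any length. For $t\in V$ let
$$p(t)=\inf\Bigl\{L^2\sum\rho(x_i)^2-\sum\rho(y_j)^2:\ t+\sum\hat y_j\le\sum\hat x_i\Bigr\}.$$
Then $p<\infty$ everywhere, $p$ is sublinear, and $p(0)=0$, so $p$ is finite. If $\ell\le p$ is linear, then
$\rho(x)^2\le\ell(\hat x)\le L^2\rho(x)^2$. Put $|x|_E^2=\ell(\hat x)$.
\end{proof}

\begin{lemma}\label{convex}
Let $\rho$ be a gauge on $X$ with $\|\cdot\|\le\rho\le C\|\cdot\|$ for some $C$. Suppose that every subspace $E$ of dimension
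at most $n$ has a Euclidean norm with $\rho\le|\cdot|_E\le L\rho$. Then $\delta_n(X)\le6L^2$.
\end{lemma}

\begin{proof}
Put $l=\lfloor n/2\rfloor$. If $l<16L^4$, John's theorem gives $d_n(X)\le\sqrt n\le6L^2$. So assume $l\ge16L^4$.
Let $W$ be the convex hull of $\{\rho\le1\}$. Its Minkowski functional $\|\cdot\|_W$ is an equivalent norm, and
$\|\cdot\|_W\le\rho\le b\|\cdot\|_W$, where $b=\sup_W\rho\le C$.

Write a given $x\in W$ as $\E\xi$, where $\xi$ is simple and $\rho(\xi)\le1$. Let $\xi_t,\xi_t'$ ($t\le l$) be independent
copies of $\xi$, let $\ep_t$ be independent signs, and put $w=x-l^{-1}\sum\xi_t$. The hypothesis, applied to the span of the $\xi_t$ and $\xi_t'$, gives
$$\E\|w\|_W\le l^{-1}\E\Bigl\|\sum\ep_t(\xi_t-\xi_t')\Bigr\|_W\le2L/\sqrt l .$$
Fix an outcome with $\|w\|_W\le2L/\sqrt l$, and let $E$ be the span of $x,\xi_1,\dots,\xi_l$. Then
$$\rho(x)\le|x|_E\le l^{-1}\sum|\xi_t|_E+|w|_E\le L+2L^2b/\sqrt l\le L+b/2 .$$
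Thus $b\le2L$, and $d_n\le2L^2$ for the norm $\|\cdot\|_W$.
\end{proof}

\begin{definition}
A {\it $(K,M)$-pair} consists of two sequences $(x_z)$, $(y_z)$ of length $M$ in $B_X$ with $(Ky_z)\prec(x_z)$.
A {\it random} pair is always assumed to take finitely many values. Its {\it intensities} are the measures on $B_X\setminus\{0\}$ given by
$$\mu(A)=\E\,\#\{z:x_z\in A\},\qquad\nu(A)=\E\,\#\{z:y_z\in A\}.$$
\end{definition}

Shorter sequences are made into pairs by adding zeros. Below, $\|(\mu-\nu)_+\|$ is the mass of the positive part of $\mu-\nu$.

\begin{proposition}\label{pairs}
Let $K\ge2$, $M\ge10n^2$ and $\delta_n(X)>150K^2$. Then for every $\eta>0$ there is a random $(K,M)$-pair with
$\|(\mu-\nu)_+\|<\eta\,\mu(S_X)$.
\end{proposition}

\begin{proof}
Suppose this fails for some $\eta$. The number $\|(\mu-\nu)_+\|$ is the maximum of $\int g\,d(\mu-\nu)$ over all
$g:B_X\to[0,1]$ with $g(0)=0$. Given finitely many pairs, the minimax theorem therefore provides such a $g$ with
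\begin{equation}\label{g}
\sum_zg(x_z)-\sum_zg(y_z)\ge\eta\,\#\{z:\|x_z\|=1\}
\end{equation}
for each of them. By the compactness of $[0,1]^{B_X}$, a single $g$ satisfies \eqref{g} for all pairs.

Taking just one non-zero $x_z$ and all $y_z=0$, we see that $g\ge\eta$ on $S_X$.
Taking just one non-zero $x_z=x$ and all $y_z=x/(K\sqrt M)$, we see that $g(x/(K\sqrt M))\le g(x)/M$.
By iteration, $g<\eta$ on some ball about the origin. Hence
$$\rho(x)=\inf\{t\ge\|x\|:\ g(\lambda x/t)<\eta\text{ for some scalar $\lambda$ with }|\lambda|=1\}\qquad(x\ne0)$$
defines a gauge with $\|\cdot\|\le\rho\le C\|\cdot\|$ for some $C$.

Let $m=n^2+1$ and $(y_j)_{j\le m}\prec(x_i)_{i\le m}$. Discard zero terms, and normalize so that $\sum\rho(x_i)^2=m$.
Choose $|\lambda_i|=1$ and $\|x_i\|\le s_i\le2\rho(x_i)$ with $g(\lambda_ix_i/s_i)<\eta$.
Put $t_j=\max(\|y_j\|,\rho(y_j)/2)$. Then $g(y_j/t_j)\ge\eta$, since either $y_j/t_j\in S_X$ or $\|y_j\|<t_j<\rho(y_j)$.

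Let $x'$ be the sequence in which $\lambda_ix_i/s_i$ is repeated $\lceil s_i^2\rceil$ times, and $y'$ the sequence in which
$y_j/t_j$ is repeated $\lfloor t_j^2/K^2\rfloor$ times. Then $Ky'\prec(y_j)\prec(x_i)\prec x'$.
The length of $x'$ is at most $5m\le M$, so the sum of $g$ over $x'$ is less than $5m\eta$.
If $y'$ had $5m$ or more terms, then $x'$ and $5m$ of those terms would violate \eqref{g}. Therefore $\sum t_j^2\le6mK^2$, and
$$\sum\rho(y_j)^2\le24K^2m\le(5K)^2\sum\rho(x_i)^2 .$$
Lemmas~\ref{LP} and~\ref{convex} now give $\delta_n(X)\le150K^2$, contrary to assumption.
\end{proof}

We next describe the subspaces which these pairs produce. All Hilbert spaces below are complex and finite-dimensional,
with norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$ linear in the first variable.
We regard them as spaces over $\K$, with inner product $(u\,|\,v)=\langle u,v\rangle$ if $\K=\mathbb C$, and
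$(u\,|\,v)=\re\langle u,v\rangle$ if $\K=\R$. Maps from them into $X$ are $\K$-linear.

\begin{definition}\label{defP}
Let $\Omega,Z$ be finite sets, $U\ne\{0\}$ a Hilbert space, and $H=\ell_2(\Omega\times Z;U)$.
A unit vector $u\in H$ is {\it flat} if $|u(\omega,z)|$ is constant. It is {\it peaked} if for each $\omega$ there is
exactly one $z$ with $u(\omega,z)\ne0$, and $|u(\omega,z)|=|\Omega|^{-1/2}$ for this $z$.

We say that $X$ has {\it property $P(M,\gamma)$} if the following holds for $|Z|=M$, for all $\Omega$ and $U$, and for every
finite-codimensional subspace $X_0$ of $X$. There are a linear map $J:H\to X_0$, and a labelling of the two classes of flat
and of peaked vectors as $\cA$ and $\cB$ in some order, such that
\begin{equation}\label{P}
\|Je\|\le1,\qquad|(u\,|\,e)|\le4\|Ju\|,\qquad|(u\,|\,f)|\le\gamma\|Ju\|\qquad(e\in\cA,\ f\in\cB,\ u\in H).
\end{equation}
\end{definition}

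Such a $J$ is one-to-one, because each class spans $H$ over $\R$.

Let $\cG$ be the compact group of unitary operators on $H$ generated by the unitaries acting on the individual copies of $U$,
and by the permutations of $\Omega\times Z$ which take each fibre $\{\omega\}\times Z$ onto a fibre.
This group is transitive on each of the two classes. So a $\cG$-invariant seminorm $a$ has one value $a_F$ on the flat vectors and one
value $a_P$ on the peaked vectors. Moreover,
\begin{equation}\label{dual}
|\langle u,f\rangle|\,a(f)\le a(u)\qquad\text{for all $u\in H$ and all flat or peaked $f$.}
\end{equation}
To see this, consider a vector fixed by the stabilizer of $f$. The coordinate unitaries show that it has the form
$c(\omega,z)f(\omega,z)$ with $c$ complex-valued. The stabilizer is transitive on the support of $f$, so $c$ is constant there.
Thus the average of $u$ over the stabilizer is $\langle u,f\rangle f$, and \eqref{dual} follows by convexity.
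Choosing a peaked $f$ which is aligned with a largest coordinate of $u$ in each fibre, we get in particular
\begin{equation}\label{lower}
a(u)\ge c_0\,a_P\,|u|,\qquad c_0=(|\Omega|\sqrt M)^{-1}.
\end{equation}

\begin{lemma}\label{two}
Let $a,b$ be $\cG$-invariant norms on $H$ with $(a_F/a_P)(b_P/b_F)\ge K/2$.
Suppose there are linear maps $A,B:H\to X_0$ with
$a(u)/2\le\|Au\|\le2a(u)$ and $b(u)/2\le\|Bu\|\le2b(u)$ for all $u$.
Then \eqref{P} can be satisfied with $\gamma=6K^{-1/2}$.
\end{lemma}

\begin{proof}
If $a_F/a_P\ge\sqrt{K/2}$, let $\cA$ be the peaked vectors and $J=A/(2a_P)$.
Then $\|Je\|\le1$ on $\cA$, and $a(u)\le4a_P\|Ju\|$. The other two inequalities follow from \eqref{dual}.
Otherwise $b_P/b_F\ge\sqrt{K/2}$, and we let $\cA$ be the flat vectors and $J=B/(2b_F)$.
\end{proof}

\begin{proposition}\label{blocks}
Let $K\ge2$ and $M\ge10n^2$.
\begin{enumerate}
\item[(a)] If $\delta_n(X)>150K^2$, then $X$ has $P(M,6K^{-1/2})$.
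\item[(b)] If $d_n(X)>K$, then $\ell_2(X)$ has $P(M,6K^{-1/2})$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (a)]
Fix $H$. By \eqref{codim} we may suppose $X_0=X$.
If $X$ has no finite cotype, the Maurey--Pisier theorem \cite{MP} shows that it contains every finite-dimensional space almost isometrically.
We then apply Lemma~\ref{two} to $a(u)=|u|$ and $b(u)=\max|u(\omega,z)|$. The product of the ratios is $\sqrt M$, which
exceeds $K$ because $150K^2<\sqrt n$. From now on, suppose that $X$ has cotype $q<\infty$.

Let $N_0$ be large; it will depend only on $H$ and $X$. Take a random pair from Proposition~\ref{pairs}, indexed by $Z$, with
$\eta=1/(N_0+M)$. Since $0<\mu(S_X)\le M$, there is an integer $N$ with $N_0\le N\mu(S_X)\le N_0+M$. Then
\begin{equation}\label{match}
\|(\mu-\nu)_+\|\le1/N .
\end{equation}
For $\varphi\in B_{X^*}$ we have $K^2\int|\varphi|^2d\nu\le\int|\varphi|^2d\mu\le\int|\varphi|^2d\nu+1/N$. As $K\ge2$, this implies
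\begin{equation}\label{weak}
\int|\varphi|^2d\nu\le\int|\varphi|^2d\mu\le2/N .
\end{equation}

For $t=1,\dots,N$ take a copy $(x^t_z),(y^t_z)$ of the random pair, a uniform point $\omega_t\in\Omega$, a uniform permutation $\pi_t$ of $Z$,
and a uniform point $(G^t_z)_{z\in Z}$ of the unit sphere of $\ell_2(Z;U)$. All these objects are independent. Define
\begin{equation}\label{AB}
Au=\sum_{t=1}^N\sum_{z\in Z}\bigl(u(\omega_t,z)\,|\,G^t_z\bigr)\,x^t_{\pi_tz},\qquad
Bu=\sum_{t=1}^N\sum_{z\in Z}\bigl(u(\omega_t,z)\,|\,G^t_z\bigr)\,y^t_{\pi_tz}.
\end{equation}
The distribution of the $t$-th term is unchanged when $u$ is moved by an element of $\cG$. So $a(u)=\E\|Au\|$ and $b(u)=\E\|Bu\|$ are
$\cG$-invariant seminorms. We verify the hypotheses of Lemma~\ref{two} in four steps.

First, $Kb_F\le a_F$. Take for $u$ a constant flat vector. The scalars $(u(\omega_t,z)\,|\,G^t_z)$, $z\in Z$, then have a joint distribution
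which is invariant under the linear isometries of the Euclidean space $\K^Z$. Condition on the pairs and the permutations.
The sequence $(Ky^t_{\pi_tz})_z$ is obtained from $(x^t_{\pi_tz})_z$ by a contraction of $\K^Z$, and a contraction is a convex combination of isometries.
Jensen's inequality gives the assertion.

Second, $a_P\le b_P+1$. For peaked $u$, the vector $Au$ is distributed as $\sum_t\sigma_t\xi_t$, where all the variables are independent.
Here $\sigma_t$ is a symmetric scalar with $0<|\sigma_t|\le1$ almost surely, whose law depends only on $H$, and $\xi_t$ has law $\mu/M$ away from $0$.
The same holds for $Bu$ with $\nu$ in place of $\mu$. Replacing $\xi_t$ by $0$, with a probability depending on its value, we can reduce
its law away from $0$ to $\min(\mu,\nu)/M$. By \eqref{match} this changes the expected norm of the sum by at most $1$.
The same reduced law can be obtained by deleting terms from the sum for $Bu$. Deleting terms does not increase the expected norm, since the $\sigma_t$ are independent and symmetric.

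Third, $a_P\to\infty$ as $N_0\to\infty$. Choose $c>0$ so that $|\sigma_t|\ge c$ with probability at least $1/2$.
The number $\Xi$ of indices $t$ with $|\sigma_t|\ge c$ and $\|\xi_t\|=1$ is binomial, with mean at least $N_0/(2M)$.
By cotype $q$, the number $a_P$ is at least a fixed multiple of $\E\,\Xi^{1/q}$, and this tends to infinity.
In particular, for large $N_0$ we have $b_P\ge a_P/2>0$. So $a$ and $b$ are norms by \eqref{lower}, and
$(a_F/a_P)(b_P/b_F)\ge K/2$.

Fourth, for $|u|\le1$,
\begin{equation}\label{var}
\operatorname{Var}\|Au\|\le4+4a(u),\qquad\operatorname{Var}\|Bu\|\le4+4b(u).
\end{equation}
This is a familiar estimate for empirical processes (cf.\ Chapter~11 of \cite{BLM}), and we include its proof.
Write $Au=\sum_tw_t$. By the Cauchy--Schwarz inequality and \eqref{weak}, $\|w_t\|\le1$ and $\E|\varphi(w_t)|^2\le2/N$ for $\varphi\in B_{X^*}$.
Let $\varphi_t$ be a norming functional for $Au-w_t$, chosen as a measurable function of that vector, and put
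$$r_t=\re\varphi_t(w_t),\qquad\Delta_t=\|Au\|-\|Au-w_t\|-r_t .$$
Then $0\le\Delta_t\le2$. Since $w_t$ is symmetric and independent of $\varphi_t$, we have $\E r_t=0$ and $\sum\E r_t^2\le2$.
If $\varphi$ norms $Au$, then $\|Au\|-\|Au-w_t\|\le\re\varphi(w_t)$. Summing over $t$ gives $\sum\E\Delta_t\le a(u)$.
The Efron--Stein inequality now yields
$$\operatorname{Var}\|Au\|\le\sum_t\E\bigl(\|Au\|-\|Au-w_t\|\bigr)^2\le2\sum_t\E r_t^2+2\sum_t\E\Delta_t^2\le4+4a(u).$$
The proof for $B$ is identical.

By \eqref{lower}, the sphere $\{u:a(u)=c_0a_P\}$ lies in the unit ball of $H$. It has a net of $a$-mesh $c_0a_P/10$ with at most $21^{\dim_\R H}$ points,
a bound independent of $N_0$. By \eqref{var} and Chebyshev's inequality, for $N_0$ large there is an outcome for which
$0.9\,a(u)\le\|Au\|\le1.1\,a(u)$ at every point of the net. For this outcome, $a(u)/2\le\|Au\|\le2a(u)$ on all of $H$.
The same applies to $B$, and Lemma~\ref{two} completes the proof.
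\end{proof}

\begin{proof}[Proof of (b)]
By Lemma~\ref{LP} there are $(y_z)_{z\in Z}\prec(x_z)_{z\in Z}$ in $X$ with $\sum\|y_z\|^2>K^2\sum\|x_z\|^2$.
Use these fixed sequences in \eqref{AB} with $N=1$, and put $a(u)=(\E\|Au\|^2)^{1/2}$ and $b(u)=(\E\|Bu\|^2)^{1/2}$.
The first step above gives $b_F\le a_F$. Also $a_P^2$ and $b_P^2$ are the same positive multiple of $\sum\|x_z\|^2$ and $\sum\|y_z\|^2$, so $b_P>Ka_P>0$.

The spaces $(H,a)$ and $(H,b)$ are isometric to subspaces of $L_2(X)$, so they embed almost isometrically in $\ell_2(X)$.
Let $A'$ be one of these embeddings, and identify $\ell_2(X)$ with $\ell_2(\ell_2(X))$. For a unit vector $(t_i)\in\ell_2$, the map
$u\mapsto(t_iA'u)_i$ induces the same norm on $H$. Its range lies in $X_0$ as soon as $(t_i)$ satisfies finitely many homogeneous linear equations.
So Lemma~\ref{two} applies again.
\end{proof}

We now come to the algebraic part of the argument. Let $\F$ be the field with three elements, with the usual dot product on $\F^l$.
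What matters in the next lemma is that $l$ may exceed any fixed power of $h$.

\begin{lemma}\label{sos}
Let $\kappa\ge10$, $h\ge\kappa^{4\kappa}$ and $1\le l\le\kappa^{\kappa^2/5}$ be integers, and let $r=2^h$.
There are matrices $B(v)$ of size $hr\times r$ and $C(v)$ of size $r\times hr$ over $\F$, depending linearly on $v\in\F^l$, such that
$C(v)B(v)=(v\cdot v)I_r$.
\end{lemma}

\begin{proof}
Choose a power $P$ of $2$ and a power $Q$ of $3$ in $(\kappa/3,\kappa]$. Put $s=PQ-1$, so that $\kappa^2/10\le s\le\kappa^2$.
A set with $\kappa^4$ elements has at least $(\kappa^4/s)^s\ge l$ subsets of size $s$. Choose distinct ones $A_1,\dots,A_l$.
The same set has at most $h$ subsets of size $P-1$, and at most $h$ of size $Q-1$.
By Lucas' theorem, $\binom j{P-1}$ is odd exactly when $P$ divides $j+1$. Likewise $\binom j{Q-1}$ is $1$ modulo $3$ when $Q$ divides $j+1$, and is $0$ modulo $3$ otherwise.

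There are $h$ pairwise anticommuting $r\times r$ matrices over $\F$ with square $I_r$, namely
$$\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(h-i)},\qquad1\le i\le h.$$
Assign distinct ones to the subsets of size $P-1$. Let $\Gamma_i$ be the product, in a fixed order, of those assigned to subsets of $A_i$.
The number of factors is $\binom s{P-1}$, which is odd and independent of $i$. So $\Gamma_i^2=\epsilon I_r$ for a sign $\epsilon$ independent of $i$, and
$$\Gamma_i\Gamma_{i'}=(-1)^{1+\binom j{P-1}}\,\Gamma_{i'}\Gamma_i,\qquad j=|A_i\cap A_{i'}| .$$
Let $u_i\in\F^h$ be the column vector which indicates the subsets of $A_i$ of size $Q-1$. Then $u_i\cdot u_{i'}=\binom j{Q-1}$, and in particular $u_i\cdot u_i=1$.
If $i\ne i'$, then $1\le j+1<PQ$, so $P$ and $Q$ do not both divide $j+1$. Hence either $u_i\cdot u_{i'}=0$, or $\Gamma_i$ and $\Gamma_{i'}$ anticommute. Put
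$$B(v)=\sum_iv_i\,u_i\otimes\Gamma_i,\qquad C(v)=\epsilon\sum_iv_i\,u_i^{\mathsf T}\otimes\Gamma_i .$$
In $C(v)B(v)=\epsilon\sum_{i,i'}v_iv_{i'}(u_i\cdot u_{i'})\Gamma_i\Gamma_{i'}$ the terms with $i\ne i'$ vanish or cancel in pairs, and the rest add up to $(v\cdot v)I_r$.
\end{proof}

With $h,l,r$ as in Lemma~\ref{sos}, put
\begin{equation}\label{F}
D=\F^{hr}\times\F^l,\qquad S=\{\beta\in\F^r:\beta_1\ne0\},\qquad F=\ell_2(D)\oplus\ell_2(D\times S).
\end{equation}
Let $P_0$ and $P_1$ be the projections of $F$ on its two summands.

\begin{proposition}\label{jump}
There are unit vectors $x_\theta,f_\theta\in F$, indexed by a finite set with the uniform probability, which have the following properties.
\begin{enumerate}
\item[(a)] For all $u\in F$,
$$3\,\E_\theta\,\langle u,f_\theta\rangle x_\theta=\frac{P_0u}{|D|}-\frac{P_1u}{|D|\,|S|}\,.$$
\item[(b)] Let $X$ have $P(3^l,\gamma)$, let $X_0\subset X$ have finite codimension, and let $U\ne\{0\}$ be a Hilbert space.
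Then there is a one-to-one linear map $J:F\otimes U\to X_0$ such that
\begin{gather*}
\|J(e\otimes w)\|\le1,\qquad\|J(x_\theta\otimes w)\|\le1,\\
|(u\,|\,e\otimes w)|\le4\|Ju\|,\qquad|(u\,|\,f_\theta\otimes w)|\le\gamma\|Ju\|
\end{gather*}
for all standard basis vectors $e$ of $F$, all unit vectors $w\in U$, all $\theta$ and all $u\in F\otimes U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z=\F^l$, $M=3^l$, and $\chi(t)=\exp(2\pi it/3)$ for $t\in\F$.
Write the standard basis of $F$ as $e(\alpha,\beta,\zeta)$, where $\alpha\in\F^{hr}$, $\beta\in S\cup\{0\}$ and $\zeta\in Z$. The first summand corresponds to $\beta=0$.
Define a second orthonormal basis $\hat e(\alpha,\beta,v)$, $v\in Z$, by the relations
$$e(\alpha,\beta,\zeta)=M^{-1/2}\sum_{v\in Z}\chi(\zeta\cdot v)\,\hat e(\alpha,\beta,v).$$
For $\theta=(\alpha,\beta,c,\zeta)\in\F^{hr}\times S\times\F\times Z$, put
\begin{align*}
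x_\theta&=M^{-1/2}\sum_v\chi(\zeta\cdot v)\ \hat e\bigl(\alpha+B(v)\beta,\ (c-v\cdot v)\beta,\ v\bigr),\\
f_\theta&=M^{-1/2}\sum_v\chi(\zeta\cdot v+v\cdot v-c)\ \hat e\bigl(\alpha+B(v)\beta,\ (c-v\cdot v)\beta,\ v\bigr).
\end{align*}

Averaging the operator $u\mapsto\langle u,f_\theta\rangle x_\theta$ over $\zeta$ removes the terms which involve two different values of $v$.
What remains is $M^{-1}\sum_v\chi(c-v\cdot v)\Pi_v$, where $\Pi_v$ is the projection on the basis vector in the $v$-th term above.
For fixed $v$, the variables $\alpha+B(v)\beta$, $\beta$ and $t=c-v\cdot v$ are independent and uniform.
After averaging over them and summing over $v$, the value $t=0$ contributes $P_0/(3|D|)$.
Since $-S=S$, the values $t=\pm1$ contribute $\chi(\pm1)P_1/(3|D||S|)$. As $\chi(1)+\chi(-1)=-1$, this proves (a).

For (b), let $\Omega=\F^{hr}\times\F^r$. For $\sigma\in\{0,1\}$, define a complex linear map $W_\sigma:F\to\ell_2(\Omega\times Z)$ by
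$$\bigl(W_\sigma\hat e(\alpha,\beta,v)\bigr)(\omega_1,\omega_2,z)=
(|\Omega|M)^{-1/2}\chi\bigl(\alpha\cdot\omega_1+(\beta+C(v)\alpha)\cdot\omega_2+v\cdot z-\sigma\,v\cdot v\bigr).$$
Distinct basis vectors go to unimodular multiples of distinct normalized characters, so $W_\sigma$ is an isometry. Consider any vector
\begin{equation}\label{form}
y=M^{-1/2}\sum_v\chi(\zeta\cdot v+\tau\,v\cdot v)\ \hat e\bigl(\alpha(v),\beta(v),v\bigr),\qquad\tau\in\{0,1\},
\end{equation}
in which $\alpha(v)$ and $\beta(v)+C(v)\alpha(v)$ are affine functions of $v$. For each $\omega\in\Omega$ there is then $z_\omega\in Z$ with
$$|W_\sigma y(\omega,z)|=|\Omega|^{-1/2}M^{-1}\Bigl|\sum_v\chi\bigl((\tau-\sigma)\,v\cdot v+v\cdot(z-z_\omega)\bigr)\Bigr| .$$
If $\tau=\sigma$, this shows that $W_\sigma y$ is peaked. If $\tau\ne\sigma$, the sum is a product of $l$ Gauss sums of modulus $\sqrt3$, and $W_\sigma y$ is flat.

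The standard basis vectors have the form \eqref{form} with $\tau=0$. So do the $x_\theta$, because by Lemma~\ref{sos}
$$(c-v\cdot v)\beta+C(v)\bigl(\alpha+B(v)\beta\bigr)=c\beta+C(v)\alpha$$
is affine in $v$. For the same reason, $\chi(c)f_\theta$ has the form \eqref{form} with $\tau=1$.
Let $J':\ell_2(\Omega\times Z;U)\to X_0$ satisfy \eqref{P}. Take $\sigma=0$ if $\cA$ is the class of peaked vectors, and $\sigma=1$ otherwise.
Then $W_\sigma\otimes I_U$ takes $e\otimes w$ and $x_\theta\otimes w$ into $\cA$, and $f_\theta\otimes w$ into $\cB$.
So $J=J'(W_\sigma\otimes I_U)$ has the required properties.
\end{proof}

We are ready to assemble the subspace. For large $k$, let $h_k=\lfloor k^{1/3}\rfloor$, let $\kappa_k$ be the largest integer $\kappa$ with $\kappa^{4\kappa}\le h_k$, and put
$$l_k=\lfloor\kappa_k^{\kappa_k^2/5}\rfloor,\qquad r_k=2^{h_k}.$$
For large $k$ these numbers satisfy the hypotheses of Lemma~\ref{sos}, and $l_k\le r_k$.
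Let $D_k,S_k,F_k$ be the corresponding objects \eqref{F}.

\begin{theorem}\label{construct}
Suppose that $X$ has $P(3^{l_k},6/k^2)$ for all large $k$. Then $X$ has a subspace without the compact approximation property.
If moreover $X=W^*$, then $W$ has a quotient without the approximation property.
\end{theorem}

\begin{proof}
Fix $k_0$ so that the hypothesis and the preceding observations hold for $k\ge k_0$. Define finite sets by
$$I_{k_0}=\F^N,\qquad I_{k+1}=I_k\times S_k,$$
where $N$ is still to be chosen. Each $I_k$ is a product of copies of $\F$, which we call its ternary coordinates, and of copies of $\F\setminus\{0\}$.
It has $N+\sum_{k_0\le j<k}(r_j-1)$ ternary coordinates. Put $m_k=h_kr_k+l_k$.
For large $k$, at least $h_k^2$ of the indices $j$ in the sum have $h_j=h_k-1$, whereas $m_k+m_{k+1}=O(h_k2^{h_k})$.
We may therefore choose $N$ so that $I_k$ has at least $m_k+m_{k+1}$ ternary coordinates for every $k\ge k_0$.
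Now choose inductively a set $\Lambda_k$ of $m_k$ ternary coordinates of $I_k$ in such a way that
\begin{equation}\label{disjoint}
\Lambda_{k+1}\text{ consists of coordinates of $I_k$ which are not in }\Lambda_k .
\end{equation}

Identify the product of the coordinates in $\Lambda_k$ with $D_k$, so that $I_k=D_k\times I_k'$.
With $H_k=\ell_2(I_k)$ and $U_k=\ell_2(I_k')$, we then have
$$H_k\oplus H_{k+1}=F_k\otimes U_k .$$
Use Proposition~\ref{jump}(b) to choose successively maps $J_k:H_k\oplus H_{k+1}\to X$, with ranges $E_k$.
After each step, choose finitely many functionals which $2$-norm $E_{k_0}+\dots+E_k$, and require all later ranges to lie in their kernels.
Then $(E_k)$ is a Schauder decomposition of its closed span $E$, with coordinate projections $Q_k$ of norm at most $4$.

For $k>k_0$, both $J_{k-1}$ and $J_k$ are defined on $H_k$. Put
$$V_ku=J_{k-1}u+J_ku\quad(u\in H_k),\qquad Y=\overline{\operatorname{span}}\,\{V_kH_k:k>k_0\}.$$
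If $y=\sum V_ju_j$ is a finite sum, then $Q_ky=J_k(u_k\oplus u_{k+1})$ for $k>k_0$. Since $J_k$ is one-to-one, the maps $y\mapsto u_k$ extend to bounded operators $R_k:Y\to H_k$, and
\begin{equation}\label{Q}
Q_ky=J_k(R_ky\oplus R_{k+1}y)\qquad(y\in Y,\ k>k_0).
\end{equation}
For a bounded operator $T$ on $Y$ and $k>k_0$, let
$$\tau_k(T)=\frac{\tr(R_kTV_k)}{\dim H_k},$$
where trace and dimension are taken over $\K$. Clearly $\tau_k(I_Y)=1$.
By the {\it standard $\K$-basis} of a space $\ell_2(I)$ we mean its standard basis, together with the multiples of these vectors by $\sqrt{-1}$ if $\K=\R$.

Suppose $T$ is compact. The number $\tau_k(T)$ is the mean of $(R_kTV_kv\,|\,v)$ over the standard $\K$-basis of $H_k$.
Each such $v$ has the form $e\otimes w$ both at step $k-1$ and at step $k$. So $\|V_kv\|\le2$, and $|(R_ky\,|\,v)|\le4\|Q_ky\|$ by \eqref{Q}.
Hence $|\tau_k(T)|\le8\|Q_kT\|$. The $Q_k$ are uniformly bounded and tend to zero pointwise, so
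\begin{equation}\label{compact}
\tau_k(T)\to0\qquad\text{for compact }T .
\end{equation}

Next we compare consecutive traces, for arbitrary $T$. Fix $k>k_0$, and let $x_\theta,f_\theta\in F_k$ be given by Proposition~\ref{jump}.
Let $w$ be uniform on the standard $\K$-basis of $U_k$, independently of $\theta$, and put $x=x_\theta\otimes w$ and $f=f_\theta\otimes w$.
By Proposition~\ref{jump}(a),
$$3\,\E\,(u\,|\,f)\,x=\frac{u^0}{\dim H_k}-\frac{u^1}{\dim H_{k+1}}\qquad(u=u^0\oplus u^1\in H_k\oplus H_{k+1}).$$
In the real case we have used $(u\,|\,f)x+(u\,|\,if)\,ix=\langle u,f\rangle x$.
Compose this operator with the operator $u\mapsto(R_k\oplus R_{k+1})T(V_ku^0+V_{k+1}u^1)$ and take traces. In view of \eqref{Q}, we obtain
\begin{equation}\label{diff}
\tau_k(T)-\tau_{k+1}(T)=3\,\E\,\varphi_f(Ty_x),
\end{equation}
where
$$\varphi_f(y)=(J_k^{-1}Q_ky\,|\,f)\quad(y\in E),\qquad y_x=V_kx^0+V_{k+1}x^1=J_{k-1}x^0+J_kx+J_{k+1}x^1 .$$
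Proposition~\ref{jump}(b) gives $\|\varphi_f\|\le24/k^2$ and $\|J_kx\|\le1$.

To estimate the other two terms of $y_x$, observe that every coordinate of $I_k$ outside $\Lambda_k$ is constant on the supports of $x^0$ and $x^1$.
By \eqref{disjoint}, these coordinates include those of $\Lambda_{k-1}$ and of $S_{k-1}$.
So, as an element of $F_{k-1}\otimes U_{k-1}$, the vector $x^0$ has the form $e\otimes w'$, with $e$ a standard basis vector and $|w'|\le1$.
They also include the coordinates of $\Lambda_{k+1}$, so $x^1$ has such a form in $F_{k+1}\otimes U_{k+1}$.
Consequently $\|J_{k-1}x^0\|\le1$ and $\|J_{k+1}x^1\|\le1$, whence $\|y_x\|\le3$.

Since $\sum k^{-2}<\infty$, summing \eqref{diff} shows that $\tau(T)=\lim_k\tau_k(T)$ exists for all $T$, and has a representation
\begin{equation}\label{nuclear}
\tau(T)=\sum_j\varphi_j(Ty_j),\qquad y_j\in Y,\quad\varphi_j\in E^*,\quad\sum_j\|\varphi_j\|\,\|y_j\|<\infty .
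\end{equation}
Here finitely many terms represent $\tau_{k_0+1}$, and the others come from \eqref{diff}.
A functional of this form is continuous for uniform convergence on compact sets.
It vanishes on the compact operators by \eqref{compact}, and $\tau(I_Y)=1$. So $Y$ fails the compact approximation property.

Finally let $X=W^*$. Each $\varphi_j$ in \eqref{nuclear} factors through a single $Q_k$. Only finitely many belong to a given $k$, and their restrictions to
$E_{k_0}+\dots+E_k$ are known once $J_k$ has been chosen. This sum is a finite-dimensional subspace of $W^*$, so each such restriction is evaluation at some
$w_j\in W$ whose norm is at most twice that of the restriction. In the induction, require in addition that all later ranges vanish at these $w_j$.
Then $\varphi_j(y)=y(w_j)$ for all $y\in E$, and $\sum\|w_j\|\,\|y_j\|<\infty$.

Let $\pi$ be the quotient map of $W$ onto $W/Y_\perp$, and regard the $y_j$ as functionals on this quotient.
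For $w\in W$ and $y\in Y$, the functional $\tau$ vanishes at the rank one operator $y'\mapsto y'(w)y$. That is, $\sum_jy_j(w)\,y(w_j)=0$.
Hence $\sum_jy_j(\pi w)\,\pi w_j=0$ for all $w$. It follows that the functional $T\mapsto\sum_jy_j(T\pi w_j)$ vanishes on the finite rank operators on $W/Y_\perp$.
Its value at the identity is $\tau(I_Y)=1$, so $W/Y_\perp$ fails the approximation property.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{l2}]
Put $n_k=\lfloor(3^{l_k}/10)^{1/2}\rfloor$, and write $\kappa=\kappa_k$. As $k\to\infty$,
$$\log k\sim12\kappa\log\kappa,\qquad\log\log n_k\sim\tfrac15\kappa^2\log\kappa,\qquad\log\psi(n_k)\sim\sqrt{2/5}\;\kappa\log\kappa .$$
Since $180\sqrt{2/5}>96$, we have $\psi(n_k)^{180}>150k^8$ for large $k$.
Apply Proposition~\ref{blocks} with $n=n_k$, $M=3^{l_k}$ and $K=k^4$.
If $\delta_n(X)>\psi(n)^{180}$ for all large $n$, then $X$ satisfies the hypothesis of Theorem~\ref{construct}.
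If $d_n(X)>\psi(n)^{180}$ for all large $n$, then $\ell_2(X)$ does. This proves Theorem~\ref{l2}, and also Theorem~\ref{main} under the hypothesis on subspaces.

Suppose now that all quotients of $X$ have the approximation property. The second assertion of Theorem~\ref{construct} shows that
$\delta_m(X^*)\le\psi(m)^{180}$ for infinitely many $m$. By Proposition~\ref{mart}, $X^*$ is reflexive, so each equivalent norm on $X^*$ is dual to one on $X$.
For any such pair of norms, an $m\times m$ contraction has the same norm on $\ell_2^m(X)$ as its transpose has on $\ell_2^m(X^*)$, and the latter is at most $d_m(X^*)$.
Lemma~\ref{LP} gives $d_n(X)\le d_m(X^*)$ for $n=\lfloor\sqrt{m-1}\rfloor$. Thus $\delta_n(X)\le\delta_m(X^*)$.
Since $\log\psi(n)\sim\log\psi(m)$, we conclude that $\delta_n(X)\le\psi(n)^{200}$ for infinitely many $n$.
\end{proof}

The exponents in Corollary~\ref{cor} cannot both be replaced by $2$. The function $\psi$, however, comes only from Lemma~\ref{sos}, and we have no reason to think that it is optimal.
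Some unbounded function is needed in Theorem~\ref{l2}, by the results of \cite{JS}. We do not know whether this is so in Theorem~\ref{main}.

\begin{question}
If $X$ has the hereditary approximation property, is the sequence $(\delta_n(X))$ bounded?
\end{question}

\begin{question}
Can $\psi(n)^{200}$ be replaced by a power of $\log\log n$ in Theorem~\ref{l2}?
\end{question}

\end{document}
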